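\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Biclique decompositions and tangencies of pseudo-segments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pseudo-segments are simple plane curves, any two of which have at most one point in common. We prove that $n$ pseudo-segments, no three through a point, have $O(n^{4/3})$ tangencies. This matches the classical lower bound and improves an upper bound of $O(n^{5/3})$. We distribute pieces of the curves among discs in which most pieces are chords, and cover the pairs of pieces in each disc by bicliques obtained from orderings. Using Welzl orders inside the discs, we also show that intersection graphs of $n$ pseudo-segments have biclique decompositions of size $O(n^{4/3}\log^{4/3}n)$, that there are $2^{O(n^{4/3}\log n)}$ such graphs, and that they have adjacency labels of $O(n^{1/3}\log^{10/3}n)$ bits. These bounds are optimal up to logarithmic factors, which for the number of graphs appear in the exponent. The curves need not be $x$-monotone.
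\end{abstract}

\section{Introduction}

We study how curves can cross and touch when every two of them meet at most once. A \emph{curve} is a simple arc in the plane. A finite family of curves is a family of \emph{pseudo-segments}, or a \emph{$1$-intersecting} family, if any two have at most one common point. We always make the customary assumptions that no three curves pass through the same point and that no endpoint lies on another curve.

A common point of two curves is a \emph{crossing} if each curve passes there from one side of the other to the opposite side. Otherwise it is a \emph{tangency}, and the curves \emph{touch}. The \emph{crossing graph} and the \emph{intersection graph} of a family have the curves as vertices. Two curves are adjacent in the first if they cross, and in the second if they cross or touch.

How many tangencies can $n$ pseudo-segments have? Take $n/2$ points and $n/2$ lines with $\Omega(n^{4/3})$ incidences, replace every point by a tiny convex arc, and bend the lines through the point so that they touch the arc. This well-known construction gives $\Omega(n^{4/3})$ tangencies; see~\cite{AK26}. Our main result is that it is optimal.

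\begin{theorem}\label{thm:main}
Every family of $n$ pseudo-segments has $O(n^{4/3})$ tangencies.
\end{theorem}

The best earlier bounds known to us are $O(n^{7/4})$, due to Keszegh and P\'alv\"olgyi~\cite{KP23}, and $O(n^{5/3})$, due to Ackerman and Keszegh~\cite{AK26}. Theorem~\ref{thm:main} also improves the bound $O(n^{4/3}\log^{1/3}n)$ of~\cite{AK26} for $x$-monotone curves.

Our approach comes from a paper of Cardinal, McCarty, and Yuditsky~\cite{CMY26}. A \emph{biclique} is a complete bipartite subgraph. A \emph{biclique decomposition} of a graph is a set of bicliques that contains each edge exactly once, and its \emph{size} is the total number of vertices in these bicliques, counted with multiplicity. It is shown in~\cite{CMY26} that a vertex ordering in which all neighborhoods consist of few intervals yields a small biclique decomposition. Such orderings are provided by a theorem of Welzl~\cite{Wel88}, and one can then bound numbers of edges one biclique at a time.

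A single ordering of all the curves is too coarse for our purposes, so we apply this idea locally. Lemma~\ref{lem:patches} distributes pieces of the curves among discs, so that all but $2n$ of the pieces are chords of their disc. In each disc we order the chords along the boundary, and also by a Welzl order. This gives our second result.

\begin{theorem}\label{thm:bicliques}
The crossing graph of any family of $n\ge2$ pseudo-segments has a biclique decomposition of size $O(n^{4/3}\log^{4/3}n)$.
\end{theorem}

By Theorem~\ref{thm:main}, the same bound holds for the intersection graph. Size $\Omega(n^{4/3}/\log n)$ is sometimes necessary; see Section~\ref{sec:count}.

\paragraph{Applications.}
The decomposition is built in Section~\ref{sec:compact}. We use it, together with the lemmas behind it, in three ways.
\begin{itemize}
\item (Section~\ref{sec:tangencies}) We prove Theorem~\ref{thm:main}. Pach conjectured that there are only $O(n)$ tangencies if every two curves have \emph{exactly} one common point. We do not prove this conjecture, but Theorem~\ref{thm:main} improves the bound $O(n^{3/2})$ of~\cite{AK26} for it.
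\item (Section~\ref{sec:count}) There are $2^{O(n^{4/3}\log n)}$ intersection graphs of $n$ labeled pseudo-segments. This improves Kyn\v{c}l's bound of $2^{O(n^{3/2}\log n)}$~\cite{Kyn13}. It matches the lower bound $2^{\Omega(n^{4/3})}$ of Fox, Pach, and Suk~\cite{FPS24} up to a factor $\log n$ in the exponent.
\item (Section~\ref{sec:labels}) These graphs have adjacency labels of $O(n^{1/3}\log^{10/3}n)$ bits, and $\Omega(n^{1/3})$ bits are needed.
\end{itemize}

\paragraph{Historical remarks.}
Most earlier results with exponent $4/3$ on these questions concern $x$-monotone curves, for which vertical lines give a way to subdivide the plane. Work of Pach and Sharir~\cite{PS91} gives $O(n^{4/3}\log^{2/3}n)$ tangencies in that setting. Pach's conjecture is known for $x$-monotone curves~\cite{AK24}, and for families whose endpoints lie in a bounded number of faces of the arrangement~\cite{GHK18}.

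Straight segments have only $2^{O(n\log n)}$ intersection graphs~\cite{PS01}. Pach and T\'oth~\cite{PT06} proved a bound of $2^{o(n^2)}$ for curves that cross pairwise a bounded number of times. Kyn\v{c}l's bound uses Welzl's spanning trees of low crossing number. Fox, Pach, and Suk~\cite{FPS24} obtained $2^{O(n^{4/3}\log^2n)}$ for $x$-monotone pseudo-segments, by combining cuttings with an encoding of set systems of bounded VC-dimension. Our count follows the same plan, with Lemma~\ref{lem:patches} in place of their cuttings.

Subdividing an arrangement and applying the K\H{o}v\'ari--S\'os--Tur\'an argument~\cite{KST54} in each part is the method of Clarkson, Edelsbrunner, Guibas, Sharir, and Welzl~\cite{CEGSW90}. Connections between biclique covers and incidence problems appear in work of Bra{\ss} and Knauer~\cite{BK03} and of Do~\cite{Do19}.

\section{Compact representations of pseudo-segments}\label{sec:compact}

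We first recall how orderings produce bicliques. We then reduce an arbitrary family to families drawn in discs, and find suitable orderings there. The union of a family of pseudo-segments is a plane graph, so we may assume that the curves are polygonal. We regard the plane as part of the sphere.

\subsection{Bicliques from orderings}

We need the key lemma of~\cite{CMY26} in its bipartite form.

\begin{lemma}[\cite{CMY26}]\label{lem:dyadic}
Let $H$ be a bipartite graph with sides $X$ and $Y\neq\emptyset$, and let $h=\lceil\log_2|Y|\rceil+1$. Suppose that $Y$ is ordered so that the neighborhood of each $x\in X$ is a union of at most $\ell$ intervals. Then $H$ has a biclique decomposition in which each vertex of $X$ lies in at most $2\ell h$ bicliques and each vertex of $Y$ in at most $h$.
\end{lemma}

\begin{proof}
Halving $Y$ repeatedly gives $h$ levels of dyadic intervals. The neighborhood of $x$ is partitioned by the maximal dyadic intervals it contains, and there are at most $2\ell$ of these on each level. For each dyadic interval, form the biclique between it and all the vertices $x$ whose partition uses it.
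\end{proof}

We say that some subsets of a set $Y$ \emph{split} $Y$ into classes, two elements being in the same class if they belong to the same subsets. The ordering in the next theorem is called a \emph{Welzl order}.

\begin{theorem}[\cite{Wel88,CW89,Hau95}]\label{thm:welzl}
For every $c$ there is a constant $c'$ with the following property. Let $\mathcal R$ be a family of subsets of an $m$-element set $Y$ such that, for all $s\ge1$, any $s$ sets of $\mathcal R$ split $Y$ into at most $cs^2$ classes. Then $Y$ can be ordered so that every set of $\mathcal R$ is a union of at most $c'\sqrt m$ intervals.
\end{theorem}

\subsection{Reduction to discs}

A \emph{patch} is a closed topological disc $D$ together with a family of pseudo-segments in $D$, its \emph{members}, that meet the boundary of $D$ only in their endpoints. A member with both endpoints on the boundary is a \emph{chord}, and any other member is a \emph{tip}.

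A chord $c$ divides $D$ into two \emph{sides}. Since another member $a$ meets $c$ at most once, $a$ crosses $c$ if and only if its endpoints lie on different sides of $c$. Otherwise all of $a$ lies in one closed side of $c$.

We construct patches from the $r$-divisions with few holes of Klein, Mozes, and Sommer.

\begin{theorem}[\cite{KMS13}]\label{thm:division}
Let $T$ be a plane triangulation with $N$ vertices and let $1\le R\le N$. Then $T$ is the union of $O(N/R)$ connected subgraphs, called regions, with the following properties. Each region has $O(R)$ vertices, of which $O(\sqrt R)$ are \emph{shared}, meaning that they also belong to another region. Each region has $O(1)$ faces, called holes, such that every shared vertex of the region is incident with a hole.
\end{theorem}

\begin{lemma}\label{lem:patches}
Let $\mathcal S$ be a family of $n\ge2$ pseudo-segments and let $\sqrt n\le q\le n$. There is a collection of patches, whose members are subarcs of curves of $\mathcal S$, such that:
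\begin{enumerate}
\item[(i)] every patch has $O(q)$ chords and $O(q^2/n)$ tips;
\item[(ii)] the patches have $O(n^2/q)$ chords and at most $2n$ tips in total;
\item[(iii)] every common point of two curves is a common point of two members of exactly one patch, apart from $O(n^2/q)$ \emph{exceptional} points, for which there is no such patch.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Regions.}
Form the plane graph whose vertices are the endpoints and common points of the curves, and whose edges are the subarcs between consecutive vertices. Subdivide $n$ times each edge incident with an endpoint. The resulting graph is simple, has maximum degree at most four, and has $N$ vertices with $n^2\le N=O(n^2)$. Add edges to obtain a triangulation, and apply Theorem~\ref{thm:division} with $R=q^2$. There are $O(n^2/q^2)$ regions.

Cut every curve at its shared vertices. Call a resulting subarc a \emph{piece} if its interior contains a common point, and discard the other subarcs. A vertex that is not shared belongs to a single region, which contains all the edges at that vertex. Hence each piece lies in a unique region, and the two pieces through a common point that is not shared lie in the same region.

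Fix a region $Q$. Each end of a piece in $Q$ is either a shared vertex or a \emph{free end}, that is, an endpoint of a curve that is not shared. There are $O(q)$ ends of the first kind. A piece with a free end contains the $n$ subdivision vertices next to that end, so there are $O(q^2/n)$ free ends. In particular, $Q$ contains $O(q)$ pieces.

\emph{Walls.}
Assign each shared vertex of $Q$ to an incident hole. Inside each hole, draw a star joining an interior point to the vertices assigned to that hole. These $O(1)$ stars meet $Q$ only in its shared vertices. Consider the graph whose nodes are the stars and the pieces in $Q$, two nodes being adjacent if they intersect. Let $K$ be a component of this graph.

If $K$ contains stars, join one of them to each of the others by a shortest path in $K$. Call the pieces on these $O(1)$ paths \emph{walls}, and let $\Gamma$ be the union of the walls and the stars of $K$. If $K$ contains no star, let $\Gamma$ be a single point lying on no curve. In both cases $\Gamma$ is connected.

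A node has at most three neighbors on any shortest path, and two pieces meet at most once. Therefore each piece of $K$ meets the walls other than itself in $O(1)$ points.

\emph{Patches.}
Remove from the sphere a thin open regular neighborhood of $\Gamma$. We take it so thin that it contains no common point or endpoint outside $\Gamma$, and meets the other pieces of $K$ only in short arcs around their points on $\Gamma$. Since $\Gamma$ is connected, what remains is a disjoint union of closed discs. Each piece of $K$ that is not a wall leaves $O(1)$ arcs in these discs, and we take these arcs as the members. We do this for all $Q$ and $K$.

Each endpoint of a member either lies on the boundary of its disc or is a free end. Thus every tip contains a free end, and (i) and (ii) follow.

Finally, consider a common point that is not shared and does not lie on a wall. It lies on two pieces of the same component $K$, and so it appears in exactly one patch. The other common points appear in no patch, and each region accounts for $O(q)$ of them. This proves (iii).
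\end{proof}

\subsection{Orderings of chords}

Chords behave like pseudolines. We use the classical representation by wiring diagrams~\cite{Goo80,FW01}: if chords of a disc cross pairwise exactly once, with no three through a point, then some homeomorphism onto a rectangle makes them $x$-monotone curves from the left side to the right side, whose crossings have distinct $x$-coordinates.

\begin{lemma}\label{lem:sweep}
In every patch, one can declare one side of each chord to be its \emph{upper} side, and find a sequence $\pi_0,\pi_1,\dots$ of orderings of the chords, so that:
\begin{enumerate}
\item[(i)] consecutive orderings differ by a swap of two adjacent chords, and no pair is swapped twice;
\item[(ii)] for each endpoint $x$ of a tip, the set $B(x)$ of chords that have $x$ on their upper side is an initial segment of some $\pi_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pull touching chords slightly apart, away from the endpoints of tips. Suppose that some two chords are now disjoint. Choose a minimal boundary arc $J$ whose ends belong to two disjoint chords $c$ and $c'$. By minimality, the interior of $J$ contains no endpoint of $c$ or $c'$, so it lies between these two chords.

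Any chord with an endpoint in the interior of $J$ would meet both $c$ and $c'$, again by minimality. This is impossible, since it starts between them and crosses each at most once. Thus the ends of $J$ are consecutive among the endpoints of chords. Attach a collar to the disc and extend all chords across it, so that $c$ and $c'$ cross once in the collar and no other pair meets there. This preserves the sides on which the old points lie.

Repeat until all chords cross pairwise, and pass to a wiring diagram. Reading the chords from bottom to top along a vertical line that moves from left to right gives the orderings.
\end{proof}

We fix such a sequence for each patch. We refer to the index $t$ as \emph{time}, and call the initial segments of the orderings $\pi_t$ \emph{prefixes}.

\begin{lemma}\label{lem:order}
In a patch with $m$ chords, any $s\ge1$ prefixes split the chords into $O(s^2)$ classes. Consequently, the chords can be ordered so that the chords crossed by any one tip form $O(\sqrt m)$ intervals.
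\end{lemma}

\begin{proof}
List the prefixes $P_1,\dots,P_s$ in order of time, and let $i<j<k$. There cannot be both a chord $c\in(P_i\cap P_k)\setminus P_j$ and a chord $c'\in P_j\setminus(P_i\cup P_k)$, since the relative order of $c$ and $c'$ would change twice. Thus the sets $\{i:c\in P_i\}$ shatter no three indices. By the Sauer--Shelah lemma~\cite{Sau72,She72}, there are at most $1+s+\binom s2$ such sets.

Theorem~\ref{thm:welzl} now orders the chords so that every prefix is a union of $O(\sqrt m)$ intervals. A tip with endpoints $x$ and $y$ crosses exactly the chords in $B(x)\mathbin{\triangle}B(y)$.
\end{proof}

For pairs of chords, the order along the boundary suffices. Let $C$ be a set of chords, and let $A$ be a set of members disjoint from $C$. We call $(C,A)$ \emph{one-sided} if, for each $c\in C$, all members of $A$ lie in the same closed side of $c$.

\begin{lemma}\label{lem:chords}
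Consider a patch with $m\ge2$ chords.
\begin{enumerate}
\item[(a)] The crossing graph of the chords has a biclique decomposition of size $O(m\log^2m)$.
\item[(b)] There are one-sided pairs $(C_i,A_i)$ of sets of chords, with $\sum_i(|C_i|+|A_i|)=O(m\log^2m)$, such that every ordered pair of distinct chords that do not cross lies in some $C_i\times A_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut the boundary of the disc at a point that is not an endpoint, so that it becomes linearly ordered. Let $u(c)<v(c)$ be the endpoints of a chord $c$. Suppose that each $c$ is given two sets $I_c$ and $J_c$, each a union of at most two boundary intervals. On two copies of the set of chords, form the bipartite graph joining $c$ to $c'$ when $u(c')\in I_c$ and $v(c')\in J_c$.

Apply Lemma~\ref{lem:dyadic} to the first condition, ordering the chords $c'$ by $u(c')$. In each resulting biclique, apply it again to the second condition, ordering by $v(c')$. This decomposes the bipartite graph so that each chord lies in $O(\log^2m)$ bicliques.

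For (a), let $I_c$ be the open interval $(u(c),v(c))$, and let $J_c$ be the part of the boundary after $v(c)$. Each crossing pair then occurs in exactly one of its two orders. For (b), use the construction twice: first with $I_c=J_c=(u(c),v(c))$, and then with $I_c=J_c$ the complement of $[u(c),v(c)]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bicliques}]
We may assume that $n$ is large. Apply Lemma~\ref{lem:patches} with $q=(n\log n)^{2/3}$, and consider a patch with $m$ chords and $p$ tips.

Lemma~\ref{lem:chords}(a) handles crossings between chords, with size $O(m\log^2n)$. Lemmas~\ref{lem:order} and~\ref{lem:dyadic} handle crossings between chords and tips, with size $O((m+p\sqrt q)\log n)$. Each crossing between two tips becomes a biclique with one edge, which contributes $O(pq^2/n)$. We treat the exceptional crossings in the same way.

Now replace each member by the curve containing it. In a biclique with at least one edge, distinct members come from distinct curves, because no curve crosses itself and no two curves cross twice. So we obtain a biclique decomposition of the crossing graph. By Lemma~\ref{lem:patches}(ii), its size is
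\[
O\!\left(\frac{n^2}{q}\log^2n+n\sqrt q\log n+q^2\right)=O(n^{4/3}\log^{4/3}n).\qedhere
\]
\end{proof}

\paragraph{Remarks.}
Applying planar separators to the plane graph formed by a family of curves is a standard technique; see for instance Fox and Pach~\cite{FP10}. The additional step in Lemma~\ref{lem:patches} is to join the holes by walls. This is cheap because a shortest path in the intersection graph meets each piece only a bounded number of times. Lemma~\ref{lem:chords}(a) is the usual two-dimensional range tree construction.

\section{Applications}

We now turn to tangencies, enumeration, and adjacency labels.

\subsection{Tangencies}\label{sec:tangencies}

In~\cite{CMY26}, the Zarankiewicz problem is treated by bounding the number of edges in each biclique of a decomposition. We count tangencies similarly, with one-sided pairs in the role of bicliques.

Let $\lambda(s)$ be the maximum length of a sequence over $s$ symbols in which consecutive terms differ and no two symbols form an alternating subsequence of length eight. These are the Davenport--Schinzel sequences of order six. We have $\lambda(2)=7$ and $\lambda(s)=O(s\log(s+1))$. We also use that a sequence over $s$ symbols with distinct consecutive terms and no subsequence $xyxy$ has length at most $2s-1$. See~\cite{SA95} for these facts.

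\begin{lemma}\label{lem:onesided}
If $(C,A)$ is one-sided, then at most $|C|+\lambda(|A|)$ pairs in $C\times A$ touch.
\end{lemma}

\begin{proof}
Assume that $A$ and $C$ are nonempty. Pull touching chords of $C$ slightly apart. Since no three members share a point, this can be done away from $A$. For each $c\in C$, take the closed side containing $A$, and let $\Omega$ be the intersection of these sides.

A chord meets a side of another chord in a connected set, so it also meets any intersection of such sides in a connected set. Add the chords one at a time. Each new chord either misses the current disc or cuts it into two discs, of which we keep one. Hence $\Omega$ is a closed disc, and each chord of $C$ meets $\Omega$ in at most one boundary arc.

All members of $A$ lie in $\Omega$, and the tangencies to be counted lie on its boundary. List them along the boundary so that the tangencies of each chord are consecutive, and record for each the member of $A$ involved. Two equal consecutive terms come from different chords. Deleting immediate repetitions therefore removes fewer than $|C|$ terms.

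It remains to exclude an alternation of length eight between two members $a$ and $b$. Delete their common point, if they have one; it is not among the listed points. This leaves at most four pairwise disjoint path-connected subsets of $\Omega$. Label each of the eight points by the subset containing it. Consecutive labels differ. There is no subsequence $xyxy$, since two paths in a disc with interleaved ends on the boundary must meet. But such a sequence over four symbols has length at most seven, a contradiction.
\end{proof}

Lemmas~\ref{lem:chords}(b) and~\ref{lem:onesided} control tangencies between chords. For chords and tips, a Welzl order and Lemma~\ref{lem:dyadic} would give one-sided pairs that prove Theorem~\ref{thm:main} up to logarithmic factors. To avoid this loss, we build the one-sided pairs from the following lemma instead. It is a combinatorial form of the construction of cuttings from simplified levels~\cite{EW86,Mat90}.

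\begin{lemma}\label{lem:sandwich}
Consider a patch with $m$ chords and an integer $1\le k\le m$. There are $O(m^2/k^2)$ pairs of sets $L_i\subseteq U_i$ of chords such that:
\begin{enumerate}
\item[(i)] $L_i$ is the intersection of two prefixes, $U_i$ is the union of two prefixes, and $|U_i\setminus L_i|\le5k$;
\item[(ii)] every prefix $P$ satisfies $L_i\subseteq P\subseteq U_i$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_j(t)$ consist of the first $j$ chords of $\pi_t$. It is empty for $j\le0$ and contains all chords for $j\ge m$. Each swap changes $P_j$ for exactly one $j$. So there is a residue class modulo $k$ such that the sets $P_j$, with $j$ in that class, change at most $m^2/k$ times in total.

For each $j$ in this class with $-k<j\le m$, partition time greedily into intervals during each of which $P_{j-k}$ and $P_{j+2k}$ together change fewer than $k$ times. Every interval but the last accounts for $k$ changes, including the change that ends it. Hence there are $O(m/k+m^2/k^2)$ intervals over all $j$. For such an interval $[t_0,t_1]$, put
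\[
L=P_{j-k}(t_0)\cap P_{j-k}(t_1),\qquad U=P_{j+2k}(t_0)\cup P_{j+2k}(t_1).
\]
Then $|L|\ge j-2k$ and $|U|\le j+3k$. We claim that $L\subseteq P_j(t)$ and $P_{j+k}(t)\subseteq U$ for all $t\in[t_0,t_1]$. This implies the lemma, since the ranges $[j,j+k)$ cover $\{0,\dots,m\}$.

Let $c\in L$. A chord that precedes $c$ at time $t$ also precedes it at time $t_0$ or at time $t_1$, as no pair is swapped twice. Thus $c$ and all its predecessors at time $t$ belong to $P_{j-k}(t_0)\cup P_{j-k}(t_1)$. This set has fewer than $j$ elements, so $c\in P_j(t)$.

Next let $c\notin U$. The set $P_{j+2k}(t_0)\cap P_{j+2k}(t_1)$ has more than $j+k$ elements. They precede $c$ at both times $t_0$ and $t_1$, and hence at time $t$. So $c\notin P_{j+k}(t)$.
\end{proof}

\begin{lemma}\label{lem:tips}
In a patch with $m\ge1$ chords and $p$ tips, and for any integer $r\ge1$, the number of tangencies between a chord and a tip is
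\[
O\!\left(mr+p\sqrt{\lceil m/r\rceil}+r^4\lambda(p)\right).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sandwich} with $k=\lceil m/r\rceil$, obtaining $O(m^2/k^2)=O(r^2)$ pairs $(L_i,U_i)$. For each endpoint $x$ of a tip, choose an index $i(x)$ with $L_{i(x)}\subseteq B(x)\subseteq U_{i(x)}$. Call a chord $c$ \emph{near} a tip $a$ if $c\in U_{i(x)}\setminus L_{i(x)}$ for some endpoint $x$ of $a$.

We first count tangencies of near pairs. Fix $i$, and let $p_i$ be the number of tips having an endpoint $x$ with $i(x)=i$. For $c\in U_i\setminus L_i$, let $d(c)$ be the number of these tips that touch $c$ from its upper side. If two tips both touch $t$ chords from the upper side, then these chords and tips form a one-sided pair. Lemma~\ref{lem:onesided} gives $2t\le t+7$, so $t\le7$. Hence
\[
\sum_{c\in U_i\setminus L_i}\binom{d(c)}2\le7\binom{p_i}2 .
\]
The sum has at most $5k$ terms, so the Cauchy--Schwarz inequality gives $\sum_c d(c)=O(k+p_i\sqrt k)$. The same argument applies to the lower side. Since $\sum_i p_i\le2p$, near pairs account for $O(m^2/k+p\sqrt k)=O(mr+p\sqrt k)$ tangencies.

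For the other pairs, note that all the sets $L_i$ and $U_i$ are built from $O(r^2)$ prefixes. By Lemma~\ref{lem:order}, these split the chords into $O(r^4)$ classes, and chords of the same class belong to the same sets $L_i$ and $U_i$. For a class $C$, let $A^+$ be the set of tips both of whose endpoints $x$ satisfy $C\subseteq L_{i(x)}$. Let $A^-$ be the set of tips both of whose endpoints $x$ satisfy $C\cap U_{i(x)}=\emptyset$. The pairs $(C,A^+)$ and $(C,A^-)$ are one-sided.

Suppose that $c\in C$ touches a tip $a$ and is not near it. Both endpoints of $a$ lie on the same side of $c$. If this is the upper side, then each endpoint $x$ satisfies $c\in B(x)\subseteq U_{i(x)}$, and hence $c\in L_{i(x)}$. So $a\in A^+$. Likewise, $a\in A^-$ if it is the lower side. By Lemma~\ref{lem:onesided}, summed over all classes, there are at most $2m+O(r^4\lambda(p))$ such tangencies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
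Let $\tau(n)$ be the maximum number of tangencies among $n$ pseudo-segments. Suppose that $n$ exceeds a sufficiently large absolute constant $n_0$. Put $r=\lceil\log_2^3n\rceil$, and apply Lemma~\ref{lem:patches} with $q=rn^{2/3}$. There are $O(n^2/q)=O(n^{4/3})$ exceptional tangencies.

By Lemmas~\ref{lem:chords}(b) and~\ref{lem:onesided}, a patch with $m$ chords has $O(m\log^3n)$ tangencies between chords. Over all patches, this gives
\[
O\!\left(\frac{n^2}{q}\log^3n\right)=O(n^{4/3}).
\]
By Lemma~\ref{lem:tips}, the total number of tangencies between chords and tips is
\[
O\!\left(r\cdot\frac{n^2}{q}+n\sqrt{q/r}+r^4n\log n\right)=O(n^{4/3}).
\]

The tips of a patch form a family of pseudo-segments of size $O(q^2/n)=O(n^{1/3}\log^6n)$, which is at most $\sqrt n$. Thus, for an absolute constant $c_0$,
\[
\tau(n)\le c_0n^{4/3}+\sum_j\tau(p_j),
\qquad\text{where } p_j\le\sqrt n\text{ and }\sum_jp_j\le2n.
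\]
Choose $c\ge2c_0$ so that $\tau(n)\le cn^{4/3}$ for all $n\le n_0$. For $n>n_0$, induction bounds the last sum by $2cn^{7/6}\le\frac c2n^{4/3}$. Hence $\tau(n)\le cn^{4/3}$ for all $n$.
\end{proof}

\subsection{The number of intersection graphs}\label{sec:count}

Fox, Pach, and Suk~\cite{FPS24} constructed $2^{\Omega(n^{4/3})}$ different intersection graphs of $n$ labeled pseudo-segments. A biclique decomposition of size $s$ can be written down with $O(s\log n)$ bits, so some of these graphs require size $\Omega(n^{4/3}/\log n)$. In the other direction, Theorem~\ref{thm:bicliques} already bounds the number of graphs by $2^{n^{4/3}\log^{O(1)}n}$. Storing the orderings instead of the bicliques gives a sharper bound.

\begin{theorem}\label{thm:count}
There are $2^{O(n^{4/3}\log n)}$ graphs on the vertex set $\{1,\dots,n\}$ that are intersection graphs of pseudo-segments.
\end{theorem}

\begin{proof}
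Apply Lemma~\ref{lem:patches} with $q=n^{2/3}$. First list all touching pairs and all exceptional crossing pairs. By Theorem~\ref{thm:main}, there are $O(n^{4/3})$ of them. Then, for each patch with $m$ chords and $p$ tips, where $m+p\ge1$, record:
\begin{itemize}
\item the curve containing each member;
\item the order of the endpoints of the chords along the boundary;
\item the ordering of the chords from Lemma~\ref{lem:order} and, for each tip, the $O(\sqrt q)$ intervals of chords that it crosses;
\item for each tip, the $O(q^2/n)$ other tips that it crosses.
\end{itemize}
Two chords cross exactly when their endpoints interleave, so this information determines the graph. It consists of $O(n^{4/3}+n^2/q+n\sqrt q+q^2)=O(n^{4/3})$ integers of $O(\log n)$ bits each.
\end{proof}

We do not know whether the factor $\log n$ in the exponent is needed.

\subsection{Adjacency labels}\label{sec:labels}

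An \emph{adjacency labeling scheme} for a class of graphs assigns a bit string to each vertex of each graph in the class, so that a fixed decoder can tell from two labels whether their vertices are adjacent~\cite{KNR92}. Labels of at most $b$ bits describe $2^{O(bn)}$ graphs on $n$ vertices. The construction of~\cite{FPS24} therefore forces $b=\Omega(n^{1/3})$ for pseudo-segments.

Cardinal and Sharir~\cite{CS26} derive labels for semialgebraic graphs from biclique decompositions in which every vertex lies in few bicliques. Theorem~\ref{thm:bicliques} only bounds the average over the vertices, so we combine several decompositions.

\begin{theorem}\label{thm:labels}
Intersection graphs of $n$ pseudo-segments have adjacency labels of $O(n^{1/3}\log^{10/3}n)$ bits.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}, every subfamily contains a curve that touches $O(n^{1/3})$ others in that subfamily. Delete such curves one at a time. Let each curve store its own number, and the numbers of the remaining curves that it touches when it is deleted. This encodes the tangencies with $O(n^{1/3}\log n)$ bits per curve. We may now pull all tangencies apart and consider only the crossing graph $G$.

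The \emph{load} of a vertex in a decomposition is the number of bicliques containing it. Let $w$ be a probability distribution on $V(G)$. Replace each curve $v$ by $\lfloor nw(v)\rfloor+1$ disjoint parallel copies, so close together that two copies cross exactly when the original curves do. This gives at most $2n$ pseudo-segments. Apply Theorem~\ref{thm:bicliques} to them, and keep only a copy of minimum load for each $v$. We obtain a biclique decomposition of $G$ with
\[
\sum_v w(v)\operatorname{load}(v)\le L,\qquad\text{where }L=O(n^{1/3}\log^{4/3}n).
\]
By the minimax theorem, there is a distribution on decompositions of $G$ under which every vertex has expected load at most $L$.

Draw $\lceil2\log_2n\rceil$ independent decompositions from this distribution. In each of them, two given vertices both have load at most $4L$ with probability at least $1/2$, by Markov's inequality. By the union bound, there is an outcome in which every pair of vertices has this property in at least one of the decompositions.

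Number all bicliques of these decompositions, using $O(\log n)$ bits for each. For every decomposition in which its load is at most $4L$, a vertex stores the numbers of its bicliques and the side of each on which it lies. This takes $O(L\log^2n)$ bits. Two curves cross if and only if their labels place them on opposite sides of a common biclique.
\end{proof}

\end{document}
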